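\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{On Fano fibrations in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\MO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathcal C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bX}{\mathbf X}
\newcommand{\bS}{\overline S}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}}

\begin{document}

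\begin{abstract}
We study fibrations of Fano type whose characteristic is large compared with the dimension of the total space. We show that the generic fibre is geometrically normal and separably rationally connected, and that its numerically trivial line bundles are trivial. Over a curve there is a section. For $\epsilon$-lc total spaces this holds in every dimension, with a bound that also depends on $\epsilon$. For klt total spaces the bound depends on the dimension alone. The klt result is unconditional in relative dimension at most three, and beyond that it assumes log resolutions and the minimal model program.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, the general fibre of a Mori fibre space is normal and rationally connected, and a Mori fibre space over a curve has a section. In characteristic $p$ the generic fibre need not even be geometrically reduced. Bernasconi and Tanaka \cite{BT} showed that del Pezzo fibrations behave well once $p\geq7$. Their generic fibres are then geometrically integral and carry no torsion line bundles, and over a curve they have sections. They left open whether the generic fibres are geometrically normal for large $p$.

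Their proof uses the classification of two-dimensional Mori fibre spaces. In higher dimension there is no such classification. Klt Fano varieties of a given dimension are also unbounded, so spreading out from characteristic zero gives no uniform bound on $p$. Our main theorem gives one.

\begin{thm}\label{main}
For each $n$ there is an integer $p_0(n)$ with the following property. Let $k$ be an algebraically closed field of characteristic $p>p_0(n)$. Let $\pi\colon V\to B$ be a projective morphism of normal quasi-projective $k$-varieties with $\pi_*\MO_V=\MO_B$ and $\dim V=n$. Suppose that $(V,\Delta)$ is klt and that $-(K_V+\Delta)$ is $\pi$-nef and $\pi$-big. Let $X$ be the generic fibre, $K=k(B)$ and $d=\dim X$. Assume that $d\leq3$, or more generally that log resolutions and the minimal model program are available in dimension $\leq d$ (Subsection \ref{ss-mmp}). Then:
\begin{enumerate}
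\item $X$ is geometrically integral and geometrically normal.
\item $X_{\overline K}$ is birational to a smooth projective separably rationally connected variety.
\item Every numerically trivial line bundle on $X$ is trivial.
\item If $B$ is a curve, then $X(K)$ is dense, so $\pi$ has a section. If moreover $V$ is $\Q$-factorial and $\rho(V/B)=1$, then $L\sim_\pi0$ for every $\pi$-numerically trivial Cartier divisor $L$.
\end{enumerate}
\end{thm}

For example, klt Fano threefolds of large characteristic are separably rationally connected, and four-dimensional Fano type fibrations over curves have sections. If the singularities are bounded, no hypothesis on $d$ is needed.

\begin{thm}\label{main-eps}
For each $n$ and $\epsilon>0$ there is an integer $p_0(n,\epsilon)$ such that the conclusions of Theorem \ref{main} hold in every relative dimension whenever $(V,\Delta)$ is $\epsilon$-lc and $p>p_0(n,\epsilon)$. Neither resolutions nor the minimal model program are assumed.
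\end{thm}

This covers all terminal Mori fibre spaces. We pass from Theorem \ref{main-eps} to Theorem \ref{main} by means of differential forms.

\begin{thm}[cf.\ Theorem \ref{t-forms}]\label{main-forms}
Let $X$ be a klt quasi-projective $n$-fold over an algebraically closed field of characteristic $p>p_0(n)$. If $n\geq4$, assume log resolutions and the minimal model program in dimension $\leq n$.
\begin{enumerate}
\item Every reflexive differential form on $X$ has at most logarithmic poles on a log resolution.
\item If $X$ is Fano, then no $\Omega_X^{[j]}$ contains a big divisorial sheaf.
\end{enumerate}
\end{thm}

We point out three limitations. The hypothesis of Theorem \ref{main} is open for $d\geq4$. The bounds are ineffective, and they depend on $\dim V$ and not only on $d$. Finally, all three theorems use the Jonsson--Musta\c t\u a conjecture in characteristic zero, whose proof is the recent preprint \cite{ZV}. It enters once, in Step 3 of the proof of Theorem \ref{t-eps}.

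\subsection{Sketch of the proof of Theorem \ref{main-eps}}
Take a sequence of generic fibres $X$ with $p\to\infty$, and let $m$ be minimal such that $|-mK_X|$ is generically finite. We construct a rational fibration on the total space whose fibre $G$ is birationally bounded, and such that sections separate jets of every fixed order transverse to $G$ (Section \ref{s-fib}). Being bounded, $G$ comes from characteristic zero. The transverse jets allow the Cartier operator to lift adjoint sections from $G$ (Section \ref{s-lift}). If $m$ were unbounded, lifting would contradict its minimality. Once $m$ is bounded, we lift the constant function together with its transverse jets. This forces $G$ to be birational to $X$ (Section \ref{s-eps}).

\subsection{Sketch of the proof of Theorem \ref{main}}
We prove the two parts of Theorem \ref{main-forms} by simultaneous induction (Section \ref{s-forms}). Part (1) follows from a version of (2) for exceptional divisors. For (2), we extract all divisors of small log discrepancy. By (1), a big sheaf of forms stays big if logarithmic poles are allowed along them. The new variety is $\epsilon$-lc with $\epsilon$ depending only on $n$, so its Mori fibres come from characteristic zero, where no such sheaf exists.

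By Theorem \ref{main-eps}, $X$ is a tower of separably rationally connected fibrations over a variety $Z$ with $K_Z$ pseudo-effective. We cannot apply the usual weak positivity theorems to $X\dashrightarrow Z$, because we do not control the singularities of the boundary on geometric fibres. We use the absolute Frobenius trace instead. It produces an error term involving $\Omega_Z$, which Theorem \ref{main-forms} shows to be harmless. It follows that $Z$ is a point (Section \ref{s-klt}).

\subsection{Related results}

\subsubsection{Fano varieties and fibrations}
Geometric normality and reducedness are studied in \cite{PW,JW} under assumptions on the Cartier index. Bernasconi and Martin \cite{BM} bound $\epsilon$-klt del Pezzo surfaces over imperfect fields when $p>5$. Threefolds of Fano type are rationally chain connected for $p>5$ \cite{GNT}. For threefolds over algebraically closed fields of large characteristic, Jiang \cite{Jia} proves boundedness and vanishing theorems, partly overlapping with work of J.~Liu cited there. Our bounds must depend on $n$, because there are Fano varieties which are not separably uniruled in every characteristic \cite[V.5]{Kol96}. A smooth example in characteristic two is given in \cite{WW}.

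\subsubsection{Methods}
Transfer from characteristic zero through boundedness appears in \cite{CTW}. The differentiation argument of Section \ref{s-fib} goes back to \cite{EKL}, and global generation of Frobenius traces to \cite{Kee,Sch}. The minimal $m$ is used in \cite{Bir}, and the extraction of divisors of small log discrepancy in \cite{MP}. Extending forms along a minimal model program is the method of \cite{GKKP}; Graf \cite{Gra} applied it to surfaces in characteristic $p$. The iteration in Section \ref{s-klt} is modelled on \cite{Pat,Eji}.

\section{Preliminaries}

\subsection{Notation}\label{ss-not}
\begin{enumerate}
\item The field $k$ is algebraically closed of characteristic $p>0$, and $K$ is finitely generated over $k$. The \emph{total dimension} of a $K$-variety $X$ is $\operatorname{trdeg}_kK(X)$. We write $\Omega_X=\Omega_{X/k}$. On the regular locus it is locally free with determinant $\MO(K_X)$.
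\item A normal projective $K$-variety with $H^0(X,\MO_X)=K$ is \emph{of Fano type} if $-(K_X+\Delta)$ is nef and big for some klt pair $(X,\Delta)$. A pair is \emph{$\epsilon$-lc} if all its log discrepancies are at least $\epsilon$.
\item A space of rational sections of a line bundle is \emph{generically finite} if the ratios of its elements contain a transcendence basis.
\item The letter $q$ denotes a power of $p$, and $\Fr_q$ is the corresponding absolute Frobenius. Let $\omega$ be the space of rational top forms. The Cartier operator induces $\C_q\colon\omega^{qi+1}\to\omega^{i+1}$, with $\C_q(\beta^q\alpha)=\beta\,\C_q(\alpha)$. On a normal variety it maps $H^0(K_X+qL)$ to $H^0(K_X+L)$ for each Weil divisor $L$.
\item A \emph{$\Q$-form} is a formal product of rational powers of nonzero rational pluricanonical forms. If $\theta$ has weight $i$ and $v=\ord_P$ for a prime divisor $P$ on some normal model, we set $v^{\log}(\theta)=\ord_P\theta+i$. On a smooth projective model $W$ this equals $v(\dv_W\theta)+iA_W(v)$, where $A_W$ is the log discrepancy. The value of a valuation on a vector space is the minimum of its values. A $\Q$-form of weight one is \emph{klt} if $v^{\log}(\theta)>0$ for all $v$, that is, if $(W,-\dv\theta)$ is sub-klt.
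\item Let $\Delta$ be an snc divisor with coefficients at most $1-\kappa$, where $0<\kappa\leq1$. Then $(W,\Delta)$ stays sub-klt after adding an effective divisor, or a power of an ideal, whose multiplicities are less than $\kappa$.
\end{enumerate}

\subsection{The minimal model program}\label{ss-mmp}
We denote by $(\mathrm M_d)$ the following statement about quasi-projective varieties of dimension $\leq d$ over $F$-finite fields of characteristic $p$.
\begin{quote}
Projective log resolutions exist. Let $(Y,B)$ be $\Q$-factorial dlt and $Y\to T$ projective. There is a terminating $(K_Y+B)$-MMP over $T$ if $Y\to T$ is birational, or if $(Y,B)$ is klt and $K_Y+B$ is not pseudo-effective over $T$.
\end{quote}
It holds for $d\leq3$ and $p>5$ \cite{CoP,Tan,DW,Wal}. When assuming it we use its standard consequences. Small $\Q$-factorialisations exist, and divisors of log discrepancy less than one can be extracted. Being of Fano type is preserved by birational contractions. If $(X,B)$ is klt and $-(K_X+B)$ is nef and big, then $K_X+\Delta\sim_\Q0$ for some klt boundary $\Delta\geq B$.

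\subsection{Bounded sequences}\label{ss-bdd}
We shall consider sequences of objects over fields whose characteristics tend to infinity. We fix a non-principal ultrafilter and omit the index. An assertion is understood to hold for a set of indices in the ultrafilter. In particular, $p$ exceeds every fixed integer.

The ultraproduct $\mathbf k$ of the ground fields has characteristic zero. It is algebraically closed if they are separably closed. Data of finite type over $\mathbf k$ are defined over a finitely generated subring $R$, and hence have \emph{reductions} over the given fields. The corresponding points of $\Spec R$ lie in every dense open subset, so properties that spread out pass to the reductions.

Conversely, a sequence of geometrically integral subvarieties of bounded degree in a fixed projective space is a reduction. On the reduction of a projective variety, so is a sequence of effective divisors of bounded degree, or of rational functions with poles of bounded degree (cf.\ \cite{DS}). We call such sequences \emph{bounded}. Varieties over $\mathbf k$ are written in bold. Bounded divisors and forms are identified with their counterparts over $\mathbf k$.

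\begin{lem}\label{l-hara}
Let $\mathbf W$ be smooth and projective, and let $A$ be an ample $\Q$-divisor on it with snc fractional part. Let $W$ be the reduction over an algebraic closure, and let $\varphi\neq0$ be a rational function on $W$, possibly unbounded. For $q\gg0$,
\[
H^0(K_W+\lceil A\rceil)\subset\C_q\bigl(\varphi\,H^0(K_W+\lceil qA\rceil)\bigr).
\]
\end{lem}

\begin{proof}
For $\varphi=1$ this holds for all $q$ by Hara's theorem \cite[Proposition 3.6, Corollary 3.8 and \S4]{Har}. Let $\Gamma$ be the divisor of zeros of $\varphi$. Klt snc pairs are strongly $F$-regular, and the multiples $tA$ have only finitely many fractional parts. So there is a $q_0$ such that
\[
(\Fr_{q_0})_*\MO(K_W+\lceil q_0tA\rceil-\Gamma)\to\MO(K_W+\lceil tA\rceil)
\]
is surjective for all integers $t$. By Serre vanishing it is surjective on global sections for $t\gg0$. Take $t=q/q_0$ and compose with the case $\varphi=1$.
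\end{proof}

\begin{thm}[{\cite[Theorem 7.3]{JM}, \cite{ZV}}]\label{t-jm}
Let $\mathfrak a_\bullet$ be a graded sequence of ideals and $\mathfrak b$ a nonzero ideal on a smooth variety $W$ of characteristic zero. If
\[
\operatorname{lct}^{\mathfrak b}(\mathfrak a_\bullet)=\sup_NN\operatorname{lct}^{\mathfrak b}(\mathfrak a_N)=\inf_{v\ \mathrm{divisorial}}\frac{A_W(v)+v(\mathfrak b)}{v(\mathfrak a_\bullet)}
\]
is finite, then it is computed by a quasi-monomial valuation.
\end{thm}

The case $\mathfrak b=\MO_W$ is due to Xu \cite{Xu}.

\subsection{Elementary extensions}

\begin{dfn}
An extension $F/K$ is \emph{elementary} if $F=K(G)$ for a smooth projective separably rationally connected $K$-variety $G$ of the following kind. There is a log smooth morphism $(\mathcal G,\partial\mathcal G)\to(\mathcal M,\partial\mathcal M)$ of projective snc pairs over $\mathbb F_p$, and $G$ is its fibre over a $K$-point of $\mathcal M\setminus\partial\mathcal M$.
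\end{dfn}

The reductions of a geometrically rationally connected variety over $\mathbf k$ give elementary extensions. Indeed, it is a base change of the generic fibre of a morphism of $\Q$-varieties. We make this morphism toroidal by \cite[Theorem 1.1]{ADK}, and spread it out together with a very free curve.

\begin{lem}\label{l-tower}
Let $Y$ be a smooth projective separably rationally connected variety over $k$, and let $F/k(Y)$ be elementary. Then every smooth projective model of $F$ is separably rationally connected.
\end{lem}

\begin{proof}
We may assume $\dim Y>0$. Remove a subset of codimension two from $Y$, so that $Y\to\mathcal M$ is a morphism and the reduced preimage $\partial Y$ of $\partial\mathcal M$ is smooth. Pull back $\mathcal G$ in the category of fine saturated log schemes, and resolve by a log blow-up. We get a smooth variety $\mathcal X$, projective and log smooth over $(Y,\partial Y)$, with function field $F$.

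A general very free curve $\PP^1\to Y$ avoids the removed set and is transverse to $\partial Y$. Near a point over $\partial Y$, the variety $\mathcal X$ is \'etale locally smooth over $Y\times_{\A^1}U$. Here $Y\to\A^1$ is an equation of $\partial Y$, and $U$ is smooth and toric. The composite $\PP^1\to\A^1$ is \'etale there, so $\mathcal X\times_Y\PP^1$ is smooth.

By \cite{dJS} this fibration over $\PP^1$ has a section $\sigma$, which lies in the smooth locus of $\mathcal X\to Y$. After attaching very free curves in fibres and smoothing the comb \cite[II.7, IV.6.10]{Kol96}, we may assume that $\sigma^*T_{\mathcal X/Y}$ is ample. Then $\sigma^*T_{\mathcal X}$ is ample, and we conclude by \cite[IV.3.7]{Kol96}.
\end{proof}

\section{Fibrations with bounded fibres}\label{s-fib}

In this section we attach a fibration with bounded fibres to any generically finite linear system.

\begin{nota}\label{n-set}
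Throughout Sections \ref{s-fib}--\ref{s-eps}, $X$ is a sequence of normal projective varieties over fields $K$, of total dimension $n$, with $H^0(X,\MO_X)=K$ and $p\to\infty$. We assume that $-K_X$ is $\Q$-effective. We fix an effective Weil divisor $D$ such that $H^0(X,D)$ is generically finite. Put $F=K(X)$, $\omega=\Omega^n_{F/k}$ and
\[
S_{l,i}=\{\sigma\in\omega^i:\dv\sigma+lD\geq0\}\simeq H^0(X,lD+iK_X),\qquad V_l=S_{l,0}.
\]
These are $k$-vector spaces, possibly of infinite dimension. The space $V_1$ contains $K$ and a transcendence basis of $F/k$. The integers $p,q,b,b',m,M$ may depend on the index. Other integers are fixed unless we say otherwise.
\end{nota}

\begin{lem}\label{l-interp}
Put $l^+=(n+2)(l+1)$.
\begin{enumerate}
\item If $lD+iK_X$ is $\Q$-effective, then $S_{l+n+2,i+1}\neq0$. In particular there is a nonzero $\gamma\in S_{n+2,-1}$.
\item The space $V_{1^+}$ generates the field $F$.
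\item Let $k'\supset k$ be algebraically closed and let $y_1,\dots,y_n\in V_l\otimes_kk'$. Let $Z$ be a finite set of $k'$-points of $\Spec(F\otimes_kk')$ at which $y$ is a system of parameters. Then $V_{l^+}\otimes k'\to\bigoplus_{z\in Z}\MO_z/(y)$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y_1,\dots,y_n\in V_l\otimes k'$ be algebraically independent. Let $\rho\colon\overline U\to\PP^n$ be the normalisation of $\PP^n\supset\Spec k'[y]$ in $\operatorname{Frac}(F\otimes k')$, and put $U=\rho^{-1}(\A^n)$. The module $\bigoplus_{j\geq0}H^0(\omega_{\overline U}(j))$ is finitely generated over the homogeneous coordinate ring of $\PP^n$. As $D$ is big, there are $b$ and $0\neq\varphi\in V_b\otimes k'$ with
\[
\varphi\,H^0(\omega_{\overline U}(j))\subset S_{jl+b,1}\otimes k'\quad\text{for all }j\geq0.
\]
Since $\varphi$ is algebraic over $k'(y)$, we may replace it by a multiple lying in $k'[y]$.

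For $q\gg0$, the sheaf $\rho_*(\Fr_q)_*\omega_{\overline U}\otimes\MO(n+1)$ is $0$-regular by Serre vanishing, hence globally generated. Also $\C_q(\varphi\,\omega_U)=\omega_U$ on the smooth locus. Thus the subspace
\[
\C_q\bigl(\varphi\,H^0(\omega_{\overline U}(q(n+1)))\bigr)\subset S_{(n+2)l,1}\otimes k'
\]
generates over $k'[y]$ an $\MO_U$-submodule of $\omega_U$ which equals $\omega_U$ on the smooth locus.

For (1), take $y$ in $V_1$. There is a $b'$ with $S_{ql+b',qi}\neq0$ for all $q$, and we multiply $\varphi$ by a nonzero element of this space. For (2), the subspace above spans $\omega$ over $k(y)$, and we multiply it by $\gamma$. For (3), each $\MO_z$ is a local ring of $U$ by Zariski's main theorem, and $\gamma$ generates the anticanonical module of $\MO_z$.
\end{proof}

\begin{prop}\label{p-fib}
There is a field $K\subset K_0\subset F$, with $F/K_0$ regular, having the following properties for all large $l$. Put $e=\operatorname{trdeg}_kK_0$ and $\q=\ker(F\otimes_kK_0\to F)$.
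\begin{enumerate}
\item The span $K_0V_l\subset F$ has bounded dimension over $K_0$, and it defines a model of $F/K_0$ of bounded degree.
\item For every $j\geq1$, the map $V_l\otimes K_0\to(F\otimes K_0)/\q^j$ has rank at least $\binom{j+e-1}{e}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal X$ be a smooth affine $k$-variety with function field $F$. Let $F'$ be a second copy of $F$, and let $x\in\mathcal X(F')$ be the diagonal point, with local ring $(\MO,\m)$. Put $V_l(j)=(V_l\otimes F')\cap\m^j$, and let $B_{l,j}\subset\Spec\MO$ be its zero set. These sets decrease with $l$ and increase with $j$. So there are $g$ and $l_1\geq1^+$ such that
\[
\max_j\dim B_{l,j}=g\quad\text{for all }l\geq l_1.
\]
Put $e=n-g$. Given $l\geq l_1$, choose $j$ with $\dim B_{l^+,j}=g$. Let $G\subset\mathcal X_{F'}$ be the closure of a $g$-dimensional component, and put $L=F'(G)$. Then $G$ is also a component of $B_{l,j}$ and of $B_{l_1,j}$.

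\step1{The image of $G$ under $V_l$ has bounded degree and bounded linear span.}

Put $N=\dim_{F'}\MO/\m^j$. Since $V_{l^+}(j)$ vanishes on $G$, the image of $V_{l^+}\otimes F'$ in $L$ has dimension at most $N$. Choose $y_1,\dots,y_e\in V_l(j)$ forming a system of parameters at the generic point of $G$. Let $z_1,\dots,z_g\in V_l\otimes F'$ restrict to a transcendence basis of $L/F'$. Let $k'$ be an algebraic closure of $F'(a_1,\dots,a_g)$, where the $a_i$ are variables.

The scheme $G_{k'}\cap\{z=a\}$ has length $[L:F'(z)]$. Its points lie over the generic point of $G$, hence over that of $\mathcal X$, and $(y,z-a)$ is a system of parameters at each of them. By Lemma \ref{l-interp}(3), $V_{l^+}\otimes k'$ surjects onto its coordinate ring. Hence $[L:F'(z)]\leq N$.

\step2{The field $L$ is separable over both $F'$ and $F$.}

The first assertion holds since $N<p$. For the second we may assume $g>0$. As $V_l$ generates $F$, it defines an immersion at $x$, so $\operatorname{mult}_xG\leq N$. Let $v$ be the valuation of an exceptional divisor of the normalised blow-up of $G$ at $x$. Its residue field has degree at most $N$ over a purely transcendental extension of $F'$, so it is separable over $F'$. Both $F$ and $F'$ lie in the valuation ring, and they have the same image in the residue field. Therefore a $p$-basis of $F$ is $p$-independent in the residue field, and hence in $L$.

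\step3{The variety $G$ is independent of $l$, and it is the fibre of a fibration.}

Let $G'\subset B_{l_1,j'}$ be a second variety obtained in this way, possibly for another $l$. Take $s\in V_{l_1}(j+j')$. A $k$-derivation of $F'$ maps $V_{l_1}(a)$ to $V_{l_1}(a-1)$. So all derivatives of $s$ of order at most $j'$ along $F'$ vanish on $G$. Since $L/F$ is separable, these derivations span the normal space of $G$ at its generic point. As $j'<p$, the function $s$ has multiplicity at least $j'$ there.

Let $y\in G(L)$ be the tautological point, and let $\iota\colon F'\simeq F\subset L$ be the second embedding. The pointed scheme $(\mathcal X_L,y)$ is the base change of $(\mathcal X_{F'},x)$ along $\iota$. We have shown that $s\in V_{l_1}(j')\otimes_\iota L$. Hence $s$ vanishes on $\iota^*G'$.

Each geometric component of $\iota^*G'$ contains $y$. The closure of its image in $\mathcal X_{F'}$ is therefore irreducible, contains $G$, and lies in the zero set of $V_{l_1}(j+j')$. By the definition of $g$, it equals $G$. So each such component is a component of $G_{\overline L}$ through $y$. There is only one of these, because $y$ is a smooth point. Applying this also with $G'=G$, we find that $G$ is geometrically integral and
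\[
\iota^*G'=G_L=\iota^*G.
\]
In particular $G'=G$.

Let $K_0\subset F'$ be the field of definition of $G$ over $k$. The last equality says that the two embeddings $F'\to L$ agree on $K_0$, so we may regard $K_0$ as a subfield of $F$. The descent of $G$ to $K_0$ has function field $K_0F=F$. Thus $F/K_0$ is regular of transcendence degree $g$, and $L=\operatorname{Frac}(F\otimes_{K_0}F')$. For $t\in K$ we have $(t\otimes1-1\otimes t)^j\in V_l(j)$, whence $t\in K_0$. Now (1) follows from Step 1.

\step4{Assertion (2) holds.}

Since $\dim B_{l_1,j}\leq g$ and $V_{l_1}(1)$ generates $\m$, there is a system of parameters $y_1,\dots,y_e\in V_{l_1}(j)$, $z_1,\dots,z_g\in V_{l_1}(1)$ of $\MO$. By Lemma \ref{l-interp}(3), $V_{l_1^+}\otimes F'$ surjects onto $\MO/(\m^j+(z))$, which has length at least $\binom{j+e-1}{e}$. It remains to note that $\q\subset\m$.
\end{proof}

\section{Lifting sections from the bounded fibre}\label{s-lift}

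We now show that adjoint sections on the fibre of Proposition \ref{p-fib} lift with arbitrary transverse jets.

\subsection{Leading forms}
Let $\mathbf k$ be the ultraproduct of the fields $K_1=K_0^{\rm sep}$. By Proposition \ref{p-fib}(1), there is a smooth projective $\mathbf k$-variety $\bG$ of dimension $g=n-e$ whose reduction $G$ has function field $F\otimes_{K_0}K_1$, and on which the elements of each $V_l$ are bounded. We replace $\bG$ by higher models freely.

Let $t_1,\dots,t_e$ be a separating transcendence basis of $K_0/k$, and put $u_a=t_a\otimes1-1\otimes t_a$. The local ring of $F\otimes_kK_1$ at the kernel of its map to $K_1(G)$ is regular with parameters $u$. Its graded ring is $K_1(G)[u]$. Let $\Sigma_{l,i}$ be the span of the leading forms of elements of $S_{l,i}\otimes K_1$. It is a space of rational $i$-canonical forms on $G\times\A^e$, which we write as polynomials in $u$, omitting the factor $(du)^i$. Its part of degree zero in $u$ is a space $\bS_{l,i}$ of forms on $G$, spanned by $S_{l,i}$.

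We apply Cartier operators after extending scalars to $\overline K_1$. This does not affect membership in these spaces.

\begin{lem}\label{l-lead}
\begin{enumerate}
\item We have $\Sigma_{l,i}\Sigma_{l',i'}\subset\Sigma_{l+l',i+i'}$ and $\C_q(\Sigma_{ql,qi+1})\subset\Sigma_{l,i+1}$. If $\Sigma_{l,i}$ is generically finite, so is $S_{l,i}$.
\item For large $l$, $\Sigma_{l,0}$ contains a generically finite space of bounded functions.
\item For large $l$, every $j$ and every $\xi\in K_1^e\setminus0$, there is a form of degree $j$ in $\Sigma_{l,0}$ which does not vanish at $u=\xi$. All coefficients of elements of $\Sigma_{l,0}$ lie in $\bS_{l,0}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $z$ be a separating transcendence basis of $F/K_0$, and write $f=\sum f_{\alpha\beta}^qu^\alpha z^\beta$ with exponents less than $q$. The leading forms of the summands cannot cancel. So $\C_q$ sends the leading form of $f\,du\,dz$ to zero or to the leading form of $\C_q(f\,du\,dz)$. The last assertion holds because elements with algebraically independent leading forms are algebraically independent.

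(2) Choose a separating transcendence basis $(z,y_1,\dots,y_e)$ of $F/k$ in $V_{1^+}$, with $z$ as above. The irreducible relations $\Phi_a(z,y_a)=0$ over $K_0$ have bounded degree. Placing their coefficients in the second tensor factor gives elements of $\q\cap(V_l\otimes K_0)$ for large $l$. Their differentials are independent modulo $\q$, so their leading forms are $e$ independent linear forms.

(3) Let $f_1,\dots,f_r$ be a basis of $K_0V_l$. Taylor expansion of the coefficients embeds $V_l\otimes K_0$ in $\bigoplus K_0[[u]]f_a$. This proves the second assertion. The derivation $\partial/\partial t_a$ of the second factor induces $-\partial/\partial u_a$ on leading forms, so $\Sigma_{l,0}$ is stable under differentiation in $u$.

Suppose that all its forms of degree $j$ vanish at $\xi$. We may take $\xi=(1,0,\dots,0)$. By differentiating, we see that its forms of degree less than $p$ have degree less than $j$ in $u_1$. So its elements of degree less than $J$ form a space of dimension $O(J^{e-1})$. This contradicts Proposition \ref{p-fib}(2).
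\end{proof}

A \emph{$\Q$-element of $\Sigma$ of degree $(l,i)$} is a product $\lambda=\prod\lambda_a^{c_a}$, where $0\neq\lambda_a\in\Sigma_{l_a,i_a}$ is bounded, $c_a\in\Q_{>0}$ and $\sum c_a(l_a,i_a)=(l,i)$. We define $\Q$-elements of $\bS$ in the same way.

\begin{prop}\label{p-lift}
Let $\lambda$ be a $\Q$-element of $\Sigma$ of degree $(l,i)\in\mathbb Z^2$. Assume that $\lambda_1$ lies in a finite-dimensional generically finite space $\Lambda\subset\Sigma_{l_1,i_1}$ of bounded forms. If $\beta$ is a rational $(i+1)$-canonical form on $\bG\times\A^e$ and $\beta/\lambda$ is klt, then $\beta\in\Sigma_{l,i+1}$.
\end{prop}

\begin{proof}
Choose a smooth projective model $\mathbf W$ on which $\Lambda/\lambda_1$ generates $\MO(N)$ for an effective nef and big divisor $N$. We may assume that $N-E$ is ample for an effective $\Q$-divisor $E$, and that all the divisors involved have snc support. Put $A=c(N-E)$, where $0<c<c_1$ is small. Let $\Gamma_q$ be the space of rational $(qi+1)$-canonical forms $\alpha$ on $W$ such that all coefficients of
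\[
\dv\alpha-q(\dv\lambda-A)
\]
exceed $-1$. Then $\beta\in\Gamma_1$. Moreover $\Gamma_q=H^0(K_W+\lceil qA'\rceil)$, where $A'=iK_W-\dv\lambda+A$ is ample. By Lemmas \ref{l-hara} and \ref{l-lead}(1), it suffices to find $\varphi\neq0$ with $\varphi\Gamma_q\subset\Sigma_{ql,qi+1}$ for infinitely many $q$.

Put $\lambda_{(q)}=\prod\lambda_a^{\lfloor qc_a\rfloor}$. For infinitely many $q$, its degree is $(ql-l',qi-i')$ with the same $(l',i')$. There is a divisor $R$, independent of $q$, such that
\[
\Gamma_q\subset\lambda_{(q)}H^0\bigl(\omega_W^{i'+1}(R+\lceil qc\rceil N)\bigr).
\]
Let $\alpha_1,\dots,\alpha_r$ generate $\bigoplus_{j\geq0}H^0(\omega_W^{i'+1}(R+jN))$ over $\operatorname{Sym}(\Lambda/\lambda_1)$. The fraction field of $\bigcup_bV_b$ is $F$, so that of $\bigcup_b\Sigma_{b,0}$ is the function field of $W$. Write $\alpha_t/\alpha_1=s_t/s_0$ with $s_t,s_0\in\Sigma_{b',0}$.

The divisor $l_1D+i_1K_X$ is big by Lemma \ref{l-lead}(1). So for some $b$ there is a nonzero $\rho\in\Sigma_{bl_1+l'-b',\,bi_1+i'+1}$. Put $\varphi=\rho s_0/(\alpha_1\lambda_1^b)$. Then $\varphi\alpha_t\lambda_1^b=\rho s_t$ lies in $\Sigma_{bl_1+l',\,bi_1+i'+1}$ for every $t$. The required inclusion follows as soon as $\lfloor qc_1\rfloor\geq\lceil qc\rceil+b$.
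\end{proof}

\subsection{Lifting with transverse jets}
Let $T_{l,i}$ be the space of rational forms $\beta$ on $\bG$ such that $\beta u^\alpha\in\Sigma_{l,i}$ for every fixed multi-index $\alpha$.

\begin{prop}\label{p-T}
\begin{enumerate}
\item All elements of $\bS_{l,i}$ are bounded. For each divisor $H$ on $\bG$ there are $l$ and $h\neq0$ with $hH^0(\bG,H)\subset T_{l,0}$.
\item Let $\lambda$ be a $\Q$-element of $\bS$ of degree $(l,i)\in\mathbb Z^2$, one of whose factors lies in a space $T_{l_1,i_1}$ that is generically finite on $\bG$. If $\beta/\lambda$ is klt on $\bG$, then $\beta\in T_{l,i+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix $l$ as in Lemma \ref{l-lead}, and a transcendence basis $z_1,\dots,z_g\in\bS_{l,0}$. For a general polynomial $P$ of degree $2g+2$, the form $dz/P(z)^{1/2}$ is klt on $\PP^g$, hence on $\bG$. We may assume that $\Delta=-\dv(dz/P^{1/2})$ is snc with coefficients at most $1-\kappa$, where $0<\kappa\leq1$. Choose $N\geq0$ with $\bS_{l,0}\subset H^0(N)$. Let $\mu\geq1$ bound the multiplicities of the members of $|N|$, and fix a rational number $0<\eta<\kappa/\mu$.

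Given $\alpha$, take $J$ with $\eta J\geq|\alpha|+e+1$. The elements of $\Sigma_{l,0}$ of degree at most $J$ in $u$ define a subsystem of $|N+JH_\infty|$ on $\bG\times\PP^e$. No fibre $\bG\times\{\xi\}$ lies in its base locus. For $\xi\in\A^e$ this is shown by the function $1$, and for $\xi\in H_\infty$ by Lemma \ref{l-lead}(3). So its base ideal has multiplicity at most $\mu$ everywhere. If $Q$ is a general element and $Q'$ the corresponding member, then $(\bG\times\PP^e,\Delta+\eta Q')$ is sub-klt. By the choice of $J$,
\[
-\dv\frac{u^\alpha\,dz\,du}{P^{1/2}Q^\eta}\leq\Delta+\eta Q'.
\]
Apply Proposition \ref{p-lift} to $\lambda=1^{1-\eta}Q^\eta P^{1/2}$, where $1\in\Sigma_{l,0}$. Its degree $((g+2)l,0)$ does not depend on $\alpha$. Hence $dz\in T_{(g+2)l,1}$.

Multiplying by powers of $dz$ shows that the elements of $\bS_{l,i}$ are bounded for $i\leq0$. In particular $\gamma$ is bounded, and multiplying by its powers treats $i>0$. Finally, $\bigcup_lT_{l,0}$ is an ideal of $\bigcup_l\bS_{l,0}$ containing $\gamma\,dz$, and the latter ring has fraction field $\mathbf k(\bG)$.

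(2) Let $\tau\in T_{l_1,i_1}$ be the factor. For small $\eta>0$, replace $\tau^\eta$ by $(\tau P(u))^\eta$, where $P$ is a general polynomial of large degree. The form $u^\alpha du/P^\eta$ is klt on $\PP^e$, and a product of klt forms is klt on the product. So Proposition \ref{p-lift} applies to $\beta u^\alpha$.
\end{proof}

The next lemma approximates sections of unbounded degree by bounded ones. We write $v(\sigma)$ for $v(\dv_G\sigma)$.

\begin{lem}\label{l-approx}
There are an integer $l_2$ and an effective divisor $E_0$ on $\bG$ such that
\[
v(\bS_{l+l_2,i+1})\leq v(\sigma)/M+v(E_0)
\]
for all $l\geq0$, $i$, $M\geq1$ and $0\neq\sigma\in S_{Ml,Mi}$, and every divisorial valuation $v$ of $G$. Here $M$, $\sigma$ and $v$ need not be bounded.
\end{lem}

\begin{proof}
Let $H\geq0$ be very ample on $\bG$, and choose $h$ with $hH^0(H)\subset T_{l',0}$. Put $l_2=(g+2)l'+1$, and let $E_0$ be the divisor of zeros of $h^{g+2}$.

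Consider infinitely many $q$ with the same remainder $b'$ modulo $M$. The module $\bigoplus_{j\geq0}H^0(\omega_G(jH))$ is finitely generated over $\operatorname{Sym}H^0(H)$. Choose a rational pluricanonical form $\varphi\neq0$ which multiplies its generators into some $\bS_{b,b'i+1}$. For $q\gg0$ and $\alpha\in H^0(\omega_G((g+1)qH))$, we have
\[
h^{(g+2)q}(u_1\cdots u_e)^{q-1}\varphi\,\sigma^{\lfloor q/M\rfloor}\alpha\in\Sigma_{q(l+l_2),\,qi+1}.
\]
Applying $\C_q$ gives $h^{g+2}\C_q(\varphi\sigma^{\lfloor q/M\rfloor}\alpha)\in\bS_{l+l_2,i+1}$.

For $q\gg0$ the sheaf $(\Fr_q)_*\omega_G\otimes\MO((g+1)H)$ is globally generated. So these traces generate the sheaf $\C_q(\varphi\sigma^{\lfloor q/M\rfloor}\omega_G)$. Locally, if $\C_q(f\omega_G)=I\omega_G$, then $f\in I^{[q]}$, and therefore $v(I)\leq v(f)/q$. Now let $q\to\infty$.
\end{proof}

\section{The $\epsilon$-lc case}\label{s-eps}

\begin{thm}\label{t-eps}
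Let $X$ be a sequence of $K$-varieties of Fano type of total dimension $n$, with $p\to\infty$. Assume that $(X,\Delta)$ is $\epsilon$-lc and that $-(K_X+\Delta)$ is nef and big. Then $K(X)/K$ is elementary, and $X_{K^{\rm sep}}$ is isomorphic in codimension one to the reduction of a variety $\bX$ of Fano type. If $-K_X$ is ample, then $X_{K^{\rm sep}}$ is the reduction of a klt Fano variety.
\end{thm}

\begin{proof}
Let $m\geq1$ be minimal such that $H^0(X,-mK_X)$ is generically finite. Fix a nonzero element $s_0$ of this space, and apply Sections \ref{s-fib} and \ref{s-lift} to $D=\dv s_0$.

\step1{Two estimates.}

Apply Lemma \ref{l-approx} with $(l,i)=(1,0)$ to the prime divisors of $G$. It gives an effective divisor $E$ on $\bG$ such that, for all $l\geq0$,
\begin{equation}\label{e-pole}
\dv_G\sigma\geq-lE\quad\text{for all }\sigma\in\bS_{l,0}.
\end{equation}

Let $v$ be a divisorial valuation of $\bG$ with value group $\mathbb Z$. Since $K_1/K_0$ is separable, its reduction is unramified over a divisorial valuation of $F/K$. Thus $v^{\log}$ can be computed on either field. As $-(K_X+\Delta)$ is nef and big, it is $\Q$-linearly equivalent to an effective divisor $\Gamma$ with $v(\Gamma)\leq\epsilon/2$. Write $M(\Delta+\Gamma)=\dv\sigma$ with $\sigma\in S_{0,-M}$. Then $v^{\log}(\sigma)\leq-M\epsilon/2$. Applying Lemma \ref{l-approx} to $\sigma^{N+1}$, we get
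\begin{equation}\label{e-disc}
v^{\log}(\bS_{l_2,-N})\leq-N\epsilon/2+A_{\bG}(v)+v(E_0)\quad\text{for all }N\geq0.
\end{equation}

\step2{The integer $m$ is bounded.}

Suppose not. Then $D+NK_X$ is $\Q$-effective for every fixed $N\in\mathbb Z$. By Lemma \ref{l-interp}(1) and Proposition \ref{p-T}(1), there is an $l$ such that $T_{l,N}$ is generically finite for every $N\in\mathbb Z$.

Let $\Theta$ be the coefficientwise infimum of $(\dv\sigma+l'E)/i$ over all $l'\geq0$, $i>0$ and $0\neq\sigma\in\bS_{l',i}$. If $0\neq\sigma'\in\bS_{l'',-i'}$ with $i'>0$, then \eqref{e-pole} applied to $\sigma^{i'}\sigma'^{\,i}$ gives $\Theta\geq-(\dv\sigma'+l''E)/i'$. So $\Theta$ is an $\mathbb R$-divisor on $\bG$, and
\begin{equation}\label{e-theta}
\dv\sigma\geq i\Theta-l'E\quad\text{for all }i\in\mathbb Z,\ \sigma\in\bS_{l',i}.
\end{equation}
Choose $0\neq\tau_N\in T_{l,N}$, and put $R_N=\dv\tau_N-N\Theta+lE\geq0$. Since $R_N+R_{-N}\sim2lE$, the degrees and multiplicities of the $R_N$ are bounded independently of $N$. It follows that $\Theta\equiv K_{\bG}$. By \eqref{e-disc} and \eqref{e-theta}, $A_{\bG}(v)+v(\Theta)\geq\epsilon/2$ for all $v$. Thus $(\bG,-\Theta)$ is sub-klt.

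Pass to a higher model, pulling back $E$ and $K_{\bG}-\Theta$. We may then assume that $\Theta$ is snc, and that $\bS_{1,0}$ generates $\MO(H)$ for an effective nef and big divisor $H$. Note that $\lceil\Theta\rceil\geq0$. For $Q\in\operatorname{Pic}^\tau(\bG)$, the divisor $H+\lceil\Theta\rceil+Q$ has no higher cohomology by Kawamata--Viehweg vanishing. Hence the set $U$ of those $Q$ for which its sections are generically finite is open. It contains $0$.

The Zariski closure of the positive multiples of any $Q$ is a subgroup, so it meets $U$. By quasi-compactness there is a $J$ such that every $Q$ satisfies $jQ\in U$ for some $1\leq j\leq J$. By Dirichlet's theorem there is an $r\geq2$ such that $r\Theta$ is as close as we like to an integral divisor $\Theta_r$ supported on $\Theta$. The integral class $Q=rK_{\bG}-\Theta_r$ is then numerically trivial. After replacing $(r,\Theta_r)$ by $(jr,j\Theta_r)$ for some $j\leq J$, we have $Q\in U$.

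For general $s_1,s_2\in\bS_{1,0}$, put $s=(s_1s_2)^{1/2}$ and $\dv s=H'-H$. Take $N\gg0$ and $\eta=(r-1)/N$. Then $\lambda=s^{1-\eta l}\tau_N^\eta$ has degree $(1,r-1)$. Let $\beta$ be an $r$-canonical form with $\dv\beta\geq\Theta_r-H-\lceil\Theta\rceil$. We have
\[
-\dv(\beta/\lambda)\leq H'+(r\Theta-\Theta_r)+(\lceil\Theta\rceil-\Theta)+\eta(R_N+lH).
\]
The first three terms form an snc divisor, independent of $N$, with coefficients less than one. The multiplicities of the last term tend to zero. So $\beta/\lambda$ is klt, and $\beta\in T_{1,r}$ by Proposition \ref{p-T}(2).

These $\beta$ form the space $H^0(H+\lceil\Theta\rceil+Q)$, which is generically finite. Hence so are $\Sigma_{1,r}$ and $S_{1,r}\simeq H^0(X,-(m-r)K_X)$. This contradicts the minimality of $m$.

\step3{There is a $\Q$-element $\lambda_0$ of $\bS$ of degree $(0,-1)$ such that $1/\lambda_0$ is klt.}

Multiplication by $s_0^l$ identifies $\bS_{l,i}$ with $\bS_{0,i-lm}$, and likewise for $T$. By \eqref{e-pole} there is an effective divisor $E'$ with $\bS_{0,-N}\subset H^0(-NK_{\bG}+NE')$ for all $N\geq0$. Let $\mathfrak a_N$ be the base ideal of this subspace. By \eqref{e-disc},
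\[
a(v):=A_{\bG}(v)+v(E')-v(\mathfrak a_\bullet)\geq\epsilon/2
\]
for every integer-valued divisorial valuation $v$. So $\operatorname{lct}^{\mathfrak b}(\mathfrak a_\bullet)\geq1$ for $\mathfrak b=\MO(-E')$.

If equality held, Theorem \ref{t-jm} would give a quasi-monomial valuation $v$ with $a(v)=0$. Choose a cone of monomial valuations containing $v$ in its interior. On it $a$ is homogeneous and convex, hence Lipschitz near $v$. There are nonzero integral points $w$ of the cone arbitrarily close to the ray through $v$. Some of them satisfy $a(w)<\epsilon/2$, a contradiction.

So $N\operatorname{lct}^{\mathfrak b}(\mathfrak a_N)>1$ for some $N\geq2$. Take for $\lambda_0$ the $N$-th root of a general element of $\bS_{0,-N}$.

\step4{We have $K_0=K$.}

Choose $N>0$ such that $T_{0,-N}$ is generically finite, and a general $\tau$ in it. For small $\eta>0$, the $\Q$-element $\lambda=\lambda_0^{1-\eta}\tau^{\eta/N}$ has degree $(0,-1)$, and $1/\lambda$ is klt. Proposition \ref{p-T}(2) gives $1\in T_{0,0}$. Thus $u_1,\dots,u_e$ are leading forms of elements of $S_{0,0}\otimes K_1=K\otimes K_1$, and so $\operatorname{trdeg}_kK\geq e$. Hence $K_0/K$ is algebraic. Since $X$ is normal and $H^0(X,\MO_X)=K$, we get $K_0=K$.

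\step5{Conclusion.}

Write $\dv\lambda=\Delta^+-\Delta^-$ on $\bG$. We may assume that this divisor is snc and that the components of $\Delta^+$ are disjoint. Then every $v$ with $v^{\log}(1/\lambda)\leq1$ is a divisor on $G$. The divisor of $\lambda$ on $X_{K_1}$ is effective, so all prime divisors of $X_{K_1}$ have this property. Thus $G\dashrightarrow X_{K_1}$ is a birational contraction. Its reduced exceptional divisor $C$ contains the support of $\Delta^-$.

The divisor $C$ is bounded. Indeed, let $P\not\subset E$ be a prime divisor at whose generic point $V_{1^+}$ defines an open immersion. By Lemma \ref{l-approx}, \eqref{e-pole} also holds for unbounded $l$. So $\MO_{G,P}$ contains the Krull domain $\MO(X_{K_1}\setminus D)$, and it is a localisation of this ring. Therefore $P$ is a divisor on $X_{K_1}$.

A function with poles only along $C$ is regular on $X_{K_1}$, so $\kappa(\bG,C)=0$. The divisor $\Delta^+$ is big because of the factor $\tau$. For small $\delta>0$, the pair $(\bG,\Delta^++\delta C)$ is klt, and its log canonical divisor is $\Q$-linearly equivalent to $\Delta^-+\delta C$. By \cite{BCHM} it has a good minimal model $\bX$. This model is of Fano type and contracts exactly $C$, so its reduction is isomorphic to $X_{K_1}$ in codimension one.

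By \cite{Zha}, $\bG$ is rationally connected. The model in Proposition \ref{p-fib}(1) is defined over $K$, so $K(X)/K$ is elementary.

Finally, let $\bX'$ be the anticanonical model of $\bX$, which is a klt Fano variety. On a common resolution, the pullback of $-K_{\bX}$ exceeds that of $-K_{\bX'}$ by an effective divisor exceptional over $\bX'$. This property spreads out. So the reduction of $\bX'$ is $\operatorname{Proj}$ of the anticanonical ring of $X_{K_1}$, which proves the last assertion.
\end{proof}

\section{Differential forms}\label{s-forms}

In this section we prove a version of Theorem \ref{main-forms} for pairs, which is suited to induction.

Let $\eta\neq0$ be a rational $j$-form over $k$ on a normal $K$-variety $X$. At the generic point of a prime divisor $P=(x=0)$, write $\eta=\eta_1+dx\wedge\eta_2$ in \'etale coordinates, where $\eta_1$ and $\eta_2$ do not involve $dx$. For $0\leq c\leq1$, put
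\[
\ord^c_P\eta=\min(\ord_P\eta_1,\ \ord_P\eta_2+c).
\]
Thus $\ord^0_P$ is the usual order, $\ord^1_P$ is the order as a logarithmic form, and $\ord_P^c=\min(\ord_P^1,\ord_P^0+c)$. For a boundary $B=\sum c_PP$, put
\[
N_X^B(\eta)=\sum_P\ord_P^{c_P}(\eta)\,P.
\]

We use the following consequence of Campana--P\u aun's semipositivity theorem for orbifold cotangent bundles \cite{CP}. If $(Y,B)$ is a projective snc pair in characteristic zero and $K_Y+B$ is pseudo-effective, then
\begin{equation}\label{e-cp}
N_Y^B(\eta)\cdot\alpha\leq(K_Y+B)\cdot\alpha\quad\text{for every movable class }\alpha.
\end{equation}

Fix $n$. By the local and global ACC theorems \cite[Theorems 1.1 and 1.5]{HMX}, there is an integer $r_0\geq2$ with the following property. Let $\bX$ be a Fano variety of dimension $\leq n$ in characteristic zero. Let $B_1$ have standard coefficients $1-1/r$ and let $S$ be reduced, both $\Q$-Cartier and numerically proportional to $K_{\bX}$. If $(\bX,B_1+(1-1/r_0)S)$ is klt with anti-nef log canonical divisor, then $(\bX,B_1+S)$ is lc with anti-nef log canonical divisor.

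For a boundary $B$, let $\overline B$ be obtained by raising every coefficient $\geq1-1/r_0$ to one.

\subsection{The bounded case}

\begin{lem}\label{l-bs}
The following holds if $p$ is large in terms of $n$. Let $X$ be a $\Q$-factorial $(1/r_0)$-lc Fano $K$-variety of Picard number one and total dimension $\leq n$. Let $(X,B)$ be klt with $-(K_X+B)$ nef, and suppose that each coefficient of $B$ is standard or at least $1-1/r_0$. Then no $N_X^{\overline B}(\eta)$ is ample.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $p\to\infty$. By Theorem \ref{t-eps}, $X_{K^{\rm sep}}$ is the reduction of a klt Fano variety $\bX$. Write $\overline B=B_1+S$ with $S=\lfloor\overline B\rfloor$. The nonzero coefficients of $B$ are at least $1/2$, so $B_1$ and $S$ are bounded.

On a small $\Q$-factorialisation of $\bX$, both divisors are numerically trivial over $\bX$, because this holds for the reductions. By the base point free theorem they are $\Q$-Cartier on $\bX$. Intersection numbers and discrepancies are preserved by reduction. So the choice of $r_0$ shows that $(\bX,\overline B)$ is lc and $-(K_{\bX}+\overline B)$ is nef, hence semiample.

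The variety $X$ and the components of $B$ are smooth over $K$ at all codimension one points of $X$. Filter $\Omega_X^j$ by the number of factors from $\Omega_{K/k}$. A nonzero coordinate of the leading term of $\eta$ is a form over $K$ whose orders are at least those of $\eta$. So we may assume that $\eta$ is a form over $K$, with $N=N^{\overline B}_X(\eta)$ of positive degree.

Embed $\Omega_{\bX}^{[j]}$ in a sum of copies of an ample line bundle $\MO(H)$. The divisor of each nonzero coordinate of $\eta$ is at least $N-\overline B$, whose degree is bounded below. So the ratios of the coordinates are bounded. After rescaling, $\eta$ is a form on $\bX$.

Choose a general $A\sim_\Q-(K_{\bX}+\overline B)$ with small coefficients. On a log resolution, take as boundary the strict transform of $\overline B+A$ plus the reduced exceptional divisor. Its log canonical divisor is $\Q$-linearly equivalent to an effective exceptional divisor. Now \eqref{e-cp} gives $N\cdot H^{\dim X-1}\leq0$, a contradiction.
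\end{proof}

\subsection{The general case}

\begin{thm}\label{t-forms}
Assume $(\mathrm M_d)$, and let $p$ be large in terms of $n$. Let $(X,B)$ be a quasi-projective klt pair over $K$ with standard coefficients, of dimension $d\geq1$ and total dimension $\leq n$. Let $\eta\neq0$ be a rational form, and put $N=N_X^{\overline B}(\eta)$.
\begin{enumerate}
\item If $X$ is $\Q$-factorial, then $\ord^1_P\eta\geq\ord_PN$ for every exceptional prime divisor $P$ over $X$.
\item If $X$ is projective and $-(K_X+B)$ is nef and big, then $N$ is not big.
\end{enumerate}
\end{thm}

Theorem \ref{main-forms} follows by taking $K=k$ and $B=0$, and passing to a small $\Q$-factorialisation.

\begin{proof}
We may assume $p>r_0$. We use induction on $d$.

\step1{Assertion (2) in dimension less than $d$ implies (1) in dimension $d$.}

Let $Y\to X$ be a log resolution on which $P$ appears. Let $B_Y$ be the strict transform of $B$ plus the reduced exceptional divisor. Run a $(K_Y+B_Y)$-MMP over $X$. It ends with $X$, because $(X,B)$ is klt and $\Q$-factorial. Denote its models by $(Y_i,B_i)$, and put $N_i=N_{Y_i}^{\overline B_i}(\eta)$.

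We prove by descending induction that $N_i$ is at least the pullback of $N$. Flips do not change coefficients. So let $\rho\colon Y_i\to Y_{i+1}$ contract a divisor $S$, and write $N_i=\rho^*N_{i+1}+cS$. It suffices to show $c\geq0$. Suppose $c<0$, so that $N_i$ is $\rho$-ample.

In $B_i-S$, replace each coefficient equal to one by $1-1/s$ with $s\gg0$, and call the result $B'$. Then $(Y_i,S+B')$ is plt, $S+\overline{B'}=\overline B_i$, and $-(K_{Y_i}+S+B')$ is $\rho$-ample. Let $B_S$ be the different on the normalisation $S^\nu$. The pair $(S^\nu,B_S)$ is klt with standard coefficients.

Rescale $\eta$ so that $\ord^1_S\eta=0$. Let $\eta_S$ be the residue of $\eta$ along $S$ if this is nonzero, and its restriction to $S$ otherwise. Then $\eta_S\neq0$. We claim that
\begin{equation}\label{e-adj}
N_{S^\nu}^{\overline B_S}(\eta_S)\geq N_i|_{S^\nu}.
\end{equation}
This contradicts (2) on the generic fibre of $S^\nu\to\rho(S)$, so it remains to prove \eqref{e-adj}.

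Let $Q$ be a prime divisor on $S^\nu$. We use the classification of plt surface pairs \cite[\S3.3]{Kol13}. At the generic point of $Q$, the index one cover of $S$ is regular, with parameters $x,y$ that are eigenfunctions, and $B'$ has at most one branch. Adding lifts of a separating transcendence basis of $k(Q)/k$ gives equivariant \'etale coordinates. So $(Y_i,S+B')$ is \'etale locally the product of a smooth variety, with coordinates $z$, and
\[
\bigl(\A^2,\ (x=0)+(1-1/s)(y=0)\bigr)/\mu_r
\]
for some $r,s\geq1$. Here $\mu_r$ acts freely outside the origin, and $p$ may divide $r$. The coefficient of $Q$ in $B_S$ is $1-1/(rs)$.

Suppose $rs<r_0$. The cover with coordinates $x,y^{1/s},z$ is tame. On it, the pullback of $N_i$ is the divisor of $\eta$ as a section of the locally free sheaf $\Omega^j(\log(x=0))$. Hence $\eta=f\eta'$, where $f$ is an equation of this pullback and $\eta'$ is a regular section. Taking the residue or restriction and dividing orders by $rs$ gives \eqref{e-adj} at $Q$.

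Suppose $rs\geq r_0$, so that $Q$ has coefficient one in $\overline B_S$. Choose an invariant Laurent monomial $\chi$ of order one in $x$. On the quotient, the reflexive forms with logarithmic poles along $(xy=0)$ are freely generated by the wedge products of $d\log\chi$, $d\log(y^r)$ and the $dz_a$. Each coefficient $f$ of $\eta$ in this basis satisfies $\dv f\geq N_i$. The function $y^r$ restricts to a uniformiser at $Q$. So the coefficients of $\eta_S$ as a logarithmic form are among the restrictions $f|_S$, and \eqref{e-adj} holds at $Q$.

\step2{Assertion (1) implies (2) in the same dimension.}

Suppose that $N$ is big. We may assume that $X$ is $\Q$-factorial. Let $X'\to X$ be a $\Q$-factorial model extracting exactly the exceptional divisors of log discrepancy at most $1/r_0$ for $(X,B)$. Let $B'$ be the crepant boundary. Then $X'$ is $(1/r_0)$-lc. The extracted divisors have coefficient one in $\overline{B'}$, so $N_{X'}^{\overline{B'}}(\eta)$ is big by (1).

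Choose a klt boundary $\Delta'\geq B'$ with $K_{X'}+\Delta'\sim_\Q0$. Since $-K_{X'}$ is big, a $K_{X'}$-MMP ends with a Mori fibre space. This MMP is crepant for $(X',\Delta')$, and it preserves being $(1/r_0)$-lc. So the generic fibre, with the transform of $B'$, satisfies the hypotheses of Lemma \ref{l-bs}. But the transform of $N_{X'}^{\overline{B'}}(\eta)$ is ample on it, a contradiction.
\end{proof}

\section{Applications to Fano fibrations}\label{s-klt}

We now remove the dependence on $\epsilon$ and prove the main theorems.

\begin{thm}\label{t-klt}
Assume $(\mathrm M_d)$, and let $p$ be large in terms of $n$. Let $X$ be a $K$-variety of Fano type, of dimension $d$ and total dimension $\leq n$. Then $K(X)/K$ is a tower of elementary extensions, and $X$ is geometrically normal.
\end{thm}

\begin{proof}
Geometric normality of a normal variety is a condition in codimension one, so we may assume that $X$ is $\Q$-factorial. Let $L\neq0$ be an effective divisor on $X$. A small multiple of $-L$ is $\Q$-linearly equivalent to a klt log canonical divisor, so we can run a $(-L)$-MMP. It ends with a variety $X'$ of Fano type and a Mori fibration on whose generic fibre $X_1$ the divisor $L$ is ample. The variety $X_1$ is klt Fano of Picard number one. Applying Theorem \ref{t-forms}(2) to determinants of subsheaves, we get
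\begin{equation}\label{e-slope}
\mu_{\max}(\Omega_{X_1})\leq0.
\end{equation}

\step1{Construction of the tower.}

Start with a regular projective model of $X$. If its canonical divisor is not pseudo-effective, an MMP gives a Mori fibration with terminal generic fibre. By Theorem \ref{t-eps}, the corresponding field extension is elementary. Repeat this with a regular projective model of the base. We obtain a regular projective $K$-variety $Z$ such that $K(X)/K(Z)$ is a tower of elementary extensions and $K_Z$ is pseudo-effective. If $\dim Z=0$, then $K(Z)=K$.

\step2{We have $\dim Z=0$.}

Suppose not. Let $A_Z\geq0$ be very ample on $Z$. Its pullback $L$ to $X$, taken in codimension one, is nonzero. Take $X'$ and $X_1$ as above. For a coherent sheaf $\mathcal V$ of positive rank on $Z$, let $\nu(\mathcal V)$ be the minimal slope of its pullback to $X_1$, modulo torsion.

By \eqref{e-slope}, semistable sheaves on $X_1$ are strongly semistable, and their tensor products are semistable. These are theorems of Mehta--Ramanathan and Ramanan--Ramanathan; see \cite[\S2 and Theorem 6.1]{Lan}. Their proofs ignore subsets of codimension two, so they apply to a normal projective model of $X_1$ over $k$, polarised by a product of nef classes. Thus $\nu$ is additive on tensor products, and $\nu(\Fr_q^*\mathcal V)=q\,\nu(\mathcal V)$.

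Since $K(X)/K(Z)$ is separable, the pullback of $\Omega_Z$ embeds in $\Omega_{X_1}$. Its degree is non-negative because $K_Z$ is pseudo-effective. So \eqref{e-slope} gives $\nu(\Omega_Z)=0$. The powers of the diagonal ideal filter $\Fr_q^*(\Fr_q)_*\mathcal V$ by quotients of the sheaves $\Omega_Z^{\otimes a}\otimes\mathcal V$. Therefore
\begin{equation}\label{e-push}
\nu\bigl((\Fr_q)_*\mathcal V\bigr)\geq\nu(\mathcal V)/q.
\end{equation}

Take a log resolution $W$ of a log Fano pair on $X'$ such that $f\colon W\to Z$ is a morphism. By Kodaira's lemma we can write
\[
K_W+\Gamma+A+cf^*A_Z=E.
\]
Here $(W,\Gamma)$ is strongly $F$-regular, $A$ is an ample $\Q$-divisor, $c>0$, and $E$ is an effective integral divisor exceptional over $X'$. After a perturbation, the denominators of $\Gamma$ and $c$ are prime to $p$. Fix $q$ such that $(q-1)\Gamma$ and $(q-1)c$ are integral, $(q-1)A$ is very ample, and the trace map
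\[
(\Fr_q)_*\MO_W\bigl((1-q)(K_W+\Gamma)-E\bigr)\to\MO_W
\]
is surjective. Put $\mathcal U=H^0(W,(q-1)A)\otimes_K\MO_Z((q-1)cA_Z)$, and let $H$ be sufficiently ample on $W$. Twisting the trace by $H+(j+1)E$ gives maps
\[
(\Fr_q)_*\bigl(f_*\MO(H+jE)^{\otimes q}\otimes\mathcal U\bigr)\to f_*\MO(H+(j+1)E).
\]
For $j=0$ this map is generically surjective, by the choice of $H$.

Put $\mathcal V_0=f_*\MO(H)$, and let $\mathcal V_{j+1}$ be the image of $(\Fr_q)_*(\mathcal V_j^{\otimes q}\otimes\mathcal U)$. Regard the generic stalks as subspaces of $K(W)$. Then $\mathcal V_1$ generically contains $\mathcal V_0$, and by induction so does every $\mathcal V_j$. In particular $\mathcal V_j\neq0$. By \eqref{e-push},
\[
\nu(\mathcal V_{j+1})\geq\nu(\mathcal V_j)+\tfrac{q-1}{q}\,c\deg(L|_{X_1}).
\]
So $\nu(\mathcal V_j)\to\infty$. On the other hand, there is a nonzero map $f^*\mathcal V_j\to\MO(H+jE)$, and $E$ is exceptional over $X'$. Hence $\nu(\mathcal V_j)$ is at most the degree of the transform of $H$ on $X_1$. This is a contradiction.

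\step3{The variety $X$ is geometrically normal.}

By Step 2, $K(X)/K$ is regular. So the wedge product $\eta$ of a basis of $\Omega_{K/k}$ is a nonzero form on $X$. The support of the effective divisor $L=N_X^0(\eta)$ consists of the prime divisors along which $X$ is not smooth over $K$. If $L\neq0$, then $N^0_{X_1}(\eta)$ is ample on the corresponding $X_1$, contrary to Theorem \ref{t-forms}(2). Thus $X$ is smooth in codimension one. The condition $S_2$ is preserved by field extensions, so $X$ is geometrically normal.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main-eps}]
In the $\epsilon$-lc case, apply Theorem \ref{t-eps} to a hypothetical sequence of counterexamples. We find that for large $p$ the extension $K(X)/K$ is elementary and $X$ is smooth in codimension one. This gives (1) and (2). In the klt case, (1) is part of Theorem \ref{t-klt}. For (2), extend the tower to $\overline K$ and apply Lemma \ref{l-tower} at each stage, using the resolutions given by $(\mathrm M_d)$.

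For (3), let $L$ be a numerically trivial Cartier divisor on $X_{\overline K}$. Let $Y$ be as in (2), and let $W$ be a normal projective model dominating both varieties. By the negativity lemma, the pullback of $L$ to $W$ is the pullback of a numerically trivial Cartier divisor on $Y$. A line bundle on $Y$ which is trivial on every rational curve is trivial \cite{BdS}. Since $X_{\overline K}$ is normal, $L\sim0$. Triviality descends to $X$ by flat base change.

For (4), let $B$ be a curve. A smooth projective separably rationally connected $K$-variety has a dense set of $K$-points, by \cite{dJS} and \cite[IV.6.10]{Kol96}. Applying this to the fibres over general $K$-points at each stage of the tower, we see that $X(K)$ is dense. So $\pi$ has a section $\sigma$.

Finally, suppose that $V$ is $\Q$-factorial with $\rho(V/B)=1$, and that $L\equiv_\pi0$. By (3) we may assume that $L$ is vertical. The fibres of $\pi$ are irreducible, so $L=\pi^*L_B$ for a $\Q$-divisor $L_B$. Then $L_B=\sigma^*L$ is integral, and $L\sim_\pi0$.
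\end{proof}

\end{document}
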